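\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\defn}[1]{\textsl{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\detlb}{detlb}

\title{Signed biclique decompositions from small discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A signed biclique decomposition writes the adjacency matrix of a graph as a sum of all-ones blocks with coefficients $\pm1$. We determine the hereditary classes of graphs that have such decompositions of almost linear size. They are exactly the classes of subpolynomial hereditary discrepancy or, equivalently, of almost linear energy. For all these classes, a decomposition can be found from the adjacency matrix alone in almost quadratic time. This gives almost quadratic algorithms for matrix multiplication and all-pairs shortest paths, stabilizer circuits of almost linear size, and a depth reduction theorem for linear circuits. We also show that a class has decompositions in which every vertex lies in a bounded number of blocks if and only if its Boolean combinations satisfy linear Zarankiewicz bounds.
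\end{abstract}

\section{Introduction}

We ask which graphs can be represented compactly by bicliques. Let $M$ be a matrix with row set $X$ and column set $Y$. A \defn{rectangle} is a set $A\times B$ with $\emptyset\ne A\subseteq X$ and $\emptyset\neq B\subseteq Y$, which we identify with its indicator matrix. A \defn{signed decomposition} of $M$ is an expression
\[
M=\sum_i \pm\,(A_i\times B_i).
\]
Its \defn{size} is $\sum_i(|A_i|+|B_i|)$. The \defn{load} of a list of rectangles is the largest number of them that use the same row or the same column. We write $\lambda(M)$ for the least load of a signed decomposition of $M$. For a graph, these terms refer to its adjacency matrix. A partition of the edges into complete bipartite subgraphs, or \defn{biclique decomposition}, gives a signed decomposition with two positive rectangles per biclique.

Cardinal, McCarty, and Yuditsky~\cite{CMY26} proved that graphs of linear neighborhood complexity, in which any $m$ vertices carry $O(m)$ distinct traces of neighborhoods, have biclique decompositions of size $O(n\log^2 n)$. They derived fast algorithms and small quantum circuits from this bound. Their condition is not necessary, as $2$-degenerate graphs already show.

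Our main result is a necessary and sufficient condition. A class is \defn{hereditary} if it is closed under taking induced subgraphs. The \defn{energy} of a graph is the sum of the absolute values of its eigenvalues. The \defn{hereditary discrepancy} $\herdisc(M)$ is the maximum of $\min_{\chi\in\{\pm1\}^{Y'}}\|M'\chi\|_\infty$ over all restrictions $M'$ of $M$ to a set $Y'$ of columns.

\begin{theorem}\label{thm:main}
For a hereditary class $\C$, the following statements about the adjacency matrices of its $n$-vertex graphs are equivalent:
\begin{enumerate}[label=(\roman*),nosep]
\item they have signed decompositions of size at most $n^{1+o(1)}$;
\item they have signed decompositions of load at most $n^{o(1)}$;
\item they have hereditary discrepancy at most $n^{o(1)}$;
\item they have energy at most $n^{1+o(1)}$;
\item their $k\times k$ submatrices have determinant at most $k^{o(k)}$ in absolute value, uniformly in $n$.
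\end{enumerate}
If these hold, then for every $\eps>0$ a randomized algorithm, given only the graph, computes a signed decomposition of load $O(n^{\eps})$ in time $O(n^{2+\eps})$.
\end{theorem}

It is easy to see that large energy rules out a small decomposition. The content of the theorem is that there is no other obstruction. Signs are needed for this; see Proposition~\ref{prop:signs}.

We deduce Theorem~\ref{thm:main} from a statement about a single matrix. The \defn{factorization norm} $\gamma_2(M)$ is the least $\gamma$ for which there are vectors with $\|u_x\|\le1$, $\|v_y\|\le\gamma$ and $M(x,y)=\langle u_x,v_y\rangle$. The \defn{VC-dimension} of a $0/1$ matrix is the largest number of rows on which the columns show all $0/1$ patterns.

\begin{theorem}\label{thm:matrix}
For every $d\ge1$ and $\eps>0$ there is $\delta>0$ such that the following holds for all large $n$. Every $n\times n$ $0/1$ matrix $M$ of VC-dimension at most $d$ with $\gamma_2(M)\le n^{\delta}$ has a signed decomposition of load at most $n^\eps$. A randomized algorithm computes one in time $O(n^{2+\eps})$.
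\end{theorem}

Since $\gamma_2(M)\le\lambda(M)\le n$, this gives $\gamma_2(M)\le\lambda(M)\le n^\eps+\gamma_2(M)^{1/\delta}$. The earlier upper bounds on $\lambda$ in terms of $\gamma_2$ that we know of~\cite{GH25,BGHJN26} need no assumption on the VC-dimension, but they are exponential in a power of $\gamma_2$. They are therefore trivial once $\gamma_2$ reaches $\log n$.

The proof starts, as with Welzl orders, by subtracting from each column a similar one. We then cover the sparse difference by small rectangles, found by random walks, and recurse inside them. The main difficulty is that the rectangles overlap while the decomposition has to be exact. Lemmas~\ref{lem:simple} and~\ref{lem:exact} resolve this.

We also characterize bounded load. A \defn{$k$-combination} of $M$ is a bipartite graph in which each vertex on one side carries a tuple $(x_1,\dots,x_k)$ of rows, each vertex on the other side carries a tuple $(y_1,\dots,y_k)$ of columns, and adjacency is a fixed Boolean function of the entries $M(x_i,y_j)$. A class of matrices has \defn{linear Zarankiewicz bounds} if there is a function $c$ such that every $K_{t,t}$-free $k$-combination of one of its members with $N$ vertices has at most $c(k,t)N$ edges.

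\begin{theorem}\label{thm:linear}
For a class of $0/1$ matrices, the following are equivalent: (i) $\lambda$ is bounded; (ii) the class has linear Zarankiewicz bounds; (iii) $\gamma_2$ is bounded.
\end{theorem}

The new implication is from (ii) to (i). It is a converse to the usual way of deriving Zarankiewicz bounds from biclique covers, and its hypothesis is purely combinatorial. The equivalence of (i) and (iii) was conjectured in~\cite{KP05,HHH23}, and a proof was recently announced by Beke, Goh, Hatami, Jaffe, and Naylor~\cite{BGHJN26}. We claim no priority for that equivalence, although our argument gives an independent proof.

\paragraph{Applications.}
Let $\C$ satisfy the conditions of Theorem~\ref{thm:main}, and fix $\eps>0$. We obtain the following.
\begin{itemize}
\item (Section~\ref{sec:mult}) The adjacency matrix of a graph in $\C$ can be multiplied with an arbitrary $n\times n$ matrix in time $O(n^{2+\eps})$. Moreover, for every hereditary class, linear circuits with coefficients $\pm1$, bounded depth and almost linear size can be replaced by such circuits of depth two.
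\item (Section~\ref{sec:apsp}) All-pairs shortest paths in $\C$ can be computed in time $O(n^{2+\eps})$.
\item (Section~\ref{sec:quantum}) Graph states of $\C$ have stabilizer circuits of size $n^{1+o(1)}$.
\end{itemize}
For linear neighborhood complexity, sharper bounds are given in~\cite{CMY26}, and time-optimal algorithms by Bonnet, Duron, Pilipczuk, Soko{\l}owski, and Toru\'nczyk~\cite{BDPST26}. Our results hold for every hereditary class with biclique decompositions of almost linear size.

\paragraph{Graph classes with small discrepancy.}
Classes of almost linear neighborhood complexity satisfy (i) by~\cite{CMY26}. Condition (ii) is preserved when a bounded number of graphs on the same vertex set are combined by a Boolean function, because load is subadditive under sums and submultiplicative under entrywise products.

A class is \defn{semilinear} if adjacency is a fixed Boolean function of a bounded number of comparisons $f_i(u)\le g_i(v)$ between real numbers attached to the vertices. Examples are circle graphs, intersection graphs of boxes in fixed dimension, and comparability graphs of posets of bounded dimension. A single comparison has load $O(\log n)$, so these classes satisfy (ii). The known construction of their biclique covers~\cite{CY25} uses the numbers $f_i(u)$ and $g_i(v)$. Our algorithm does not.

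\begin{corollary}\label{cor:semilinear}
For every semilinear class and every $\eps>0$, all-pairs shortest paths and the product of the adjacency matrix with any $n\times n$ matrix can be computed in randomized time $O(n^{2+\eps})$, without a geometric representation of the graph.
\end{corollary}

Corollary~\ref{cor:depth} gives further examples, including all classes of bounded symmetric difference.

\paragraph{Historical remarks.}
Feder and Motwani~\cite{FM95} introduced biclique decompositions as a way to speed up graph algorithms. Their signed version is a linear circuit of depth two, or a range counting structure that may subtract. Lower bounds for such structures have long been derived from determinants~\cite{Mor73,Pud00}, and from eigenvalues and discrepancy~\cite{Cha00,Lar14}. Theorem~\ref{thm:main} shows that for hereditary classes these methods always detect a polynomial lower bound on the size of signed decompositions when there is one.

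Load is polynomially equivalent to the number of terms in a signed sum of \defn{blocky} matrices, which are unions of rectangles sharing no row or column. Such sums were studied by Hambardzumyan, Hatami, and Hatami~\cite{HHH23}. Goh and Hatami~\cite{GH25} proved the bound $2^{O(\gamma^7)}\log^2n$ for matrices with $\gamma_2\le\gamma$. The link between $\gamma_2$ and the Zarankiewicz problem is due to Balla, Hambardzumyan, and Tomon~\cite{BHT25,Tom25}.

\section{Compact representations from small discrepancy}

We first reduce Theorem~\ref{thm:main} to Theorem~\ref{thm:matrix}. We then construct covers by dense rectangles, turn them into exact signed sums, and give the recursive algorithm. At the end we show that signs cannot be avoided. Logarithms are binary.

\subsection{Factorization norms and discrepancy}

The function $\gamma_2$ is a norm. It does not increase when rows or columns are deleted or duplicated, and $\gamma_2(A\circ B)\le\gamma_2(A)\gamma_2(B)$ for the entrywise product. We have $\gamma_2\le\lambda$, by taking vectors with one coordinate per rectangle. Let $\detlb(M)$ be the maximum of $|\det B|^{1/k}$ over all $k$ and all $k\times k$ submatrices $B$ of $M$.

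\begin{theorem}[\cite{LSV86,MNT20}]\label{thm:mnt}
Every real $n\times n$ matrix $M$ with $n\ge2$ satisfies
\[
\detlb(M)\le2\herdisc(M),\quad \gamma_2(M)\le O(\log n)\detlb(M),\quad \herdisc(M)\le O(\sqrt{\log n})\,\gamma_2(M).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:matrix}]
Clearly (ii) implies (i), and it implies (iii) by Theorem~\ref{thm:mnt}. The energy is the trace norm of the adjacency matrix, and $A\times B$ has trace norm $\sqrt{|A||B|}\le|A|+|B|$. So (i) implies (iv).

A $k\times k$ submatrix $B$ lies in the adjacency matrix of an induced subgraph with at most $2k$ vertices. Hence (iii) implies (v) by Theorem~\ref{thm:mnt}. Also (iv) implies (v), since $|\det B|^{1/k}$ is at most the mean of the singular values of $B$, and the trace norm does not increase when we pass to a submatrix.

Now assume (v). Then $\detlb\le n^{o(1)}$, and so $\gamma_2\le n^{o(1)}$. A matrix of VC-dimension at least $k$ contains every nonsingular $0/1$ matrix of order $k$. When $k+1$ is a power of two, a Hadamard matrix yields one with determinant $\pm(k+1)^{(k+1)/2}2^{-k}$. So the VC-dimension is bounded on $\C$. Theorem~\ref{thm:matrix} now applies for every $\eps>0$, which gives (ii) and the algorithm.
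\end{proof}

In Sections~\ref{sec:dense} to~\ref{sec:alg}, all matrices have at most $n$ rows and $n$ columns, $\eps$ and $\eta$ lie in $(0,1)$, and $n$ is large in terms of the fixed parameters. Our algorithms fail with probability $n^{-\omega(1)}$ and are called polynomially many times, so we may ignore failures. An algorithm for a matrix on $X\times Y$ is \defn{$\eps$-fast} if it takes time $O(n^{1+\eps}(|X|+|Y|))$. A \defn{cover} of a $0/1$ matrix is a list of rectangles whose union contains all its ones. These rectangles may also contain zeros.

\subsection{Covers by dense rectangles}\label{sec:dense}

We first show that a sparse matrix of small norm can be covered by small rectangles.

\begin{lemma}\label{lem:shrink}
For all $\eta,\eps$ there is $\delta>0$ with the following property. Let $\Gamma$ be a $0/1$ matrix on $X\times Y$ with $\gamma_2(\Gamma)\le n^\delta$ and at most $n^{-\eta}|X|$ ones in each column. Then an $\eps$-fast algorithm finds a cover of load at most $n^\eps$ whose rectangles have at most $n^{-\eta/4}|X|$ rows each.
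\end{lemma}

\begin{proof}
Put $m=|X|$. We may assume that $\Gamma\ne0$, so $m\ge n^\eta$. Set
\[
t=\lceil2/\eps\rceil,\quad \delta=\frac{\eps\eta}{100t},\quad \gamma=n^\delta,\quad \theta=\tfrac12(2\gamma)^{-2t},\quad\beta=n^{-1/(2t)}.
\]
Then $\theta\ge n^{-\eps\eta/30}$ and $\beta\ge n^{-\eps/4}$.

\emph{The algorithm.} We perform $\lfloor n^\eps\rfloor$ rounds. In each round, regard the uncovered ones as the edges of a bipartite graph. Group the rows by degree into dyadic ranges, and let $E$ consist of the edges of the group with the most edges. Choose $j\in\{0,\dots,2t-1\}$ and a power of two $N\le n^{-\eta/3}m$ uniformly at random.

Each row incident to $E$ starts $N$ independent simple random walks in $E$, whose length is the even member of $\{j,j+1\}$. Each column incident to $E$ does the same with the odd member. All walks end in rows. Let $S(z)$ be the set of endpoints of the walks started at $z$. Order the rows at random, and label $z$ by the first element of $S(z)$. For each label that occurs on both sides, output the rectangle of rows and columns with that label, unless it has more than $n^{-\eta/4}m$ rows.

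A round has load at most one and takes time $O(n(|X|+|Y|))$. It suffices to prove that it covers, in expectation, at least a fraction $n^{-\eps/2}$ of the uncovered ones. The expected number of ones left at the end is then $n^{-\omega(1)}$.

\emph{Almost orthogonal vectors.} Write $\Gamma(x,y)=\langle u_x,v_y\rangle$ with $\|u_x\|\le1$ and $\|v_y\|\le\gamma$. Let $\Sigma=\sum_xu_xu_x^{T}$, and let $\Pi$ be the projection onto the eigenspaces of $\Sigma$ with eigenvalue greater than $n^{-\eta/2}m$. Since $v_y^T\Sigma v_y=\sum_x\Gamma(x,y)^2\le n^{-\eta}m$, we have $\|\Pi v_y\|^2\le n^{-\eta/2}\le1/4$. So the vectors $w_x=u_x-\Pi u_x$ have norm at most one and satisfy
\begin{equation}\label{eq:vectors}
\langle w_x,v_y\rangle\ge\tfrac12\ \text{ if }\Gamma(x,y)=1,\qquad \sum_{x'}\langle w_x,w_{x'}\rangle^2=w_x^T\Sigma w_x\le n^{-\eta/2}m .
\end{equation}
In particular, $B(x)=\{x':\langle w_x,w_{x'}\rangle\ge\theta\}$ has at most $n^{-\eta/2}m/\theta^2$ elements.

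\emph{The walk remembers its start.} Let $z_0,\dots,z_{2t}$ be a simple random walk in $E$, where the row $z_0$ is chosen with probability proportional to its degree. Each pair $z_iz_{i+1}$ is a uniformly random edge of $E$. By~\eqref{eq:vectors},
\[
\E\langle w_{z_0},w_{z_2}\rangle=\E\big\|\E[w_{z_0}\mid z_1]\big\|^2\ge(2\gamma)^{-2}.
\]
The two-step operator of the walk is self-adjoint and positive semidefinite with respect to the law of $z_0$, and $\E\|w_{z_0}\|^2\le1$. Jensen's inequality for its spectral measure gives $\E\langle w_{z_0},w_{z_{2t}}\rangle\ge(2\gamma)^{-2t}=2\theta$. Hence $z_0\in B(z_{2t})$ with probability at least $\theta$.

Let $p_i(x\mid z)$ be the probability that a walk of length $i$ from $z$ ends in $x$. By reversibility, this is also $\Pr[z_0=x\mid z_i=z]$. Define the random variable $\pi_i=p_i(z_0\mid z_i)$, and let $\tau=\theta^3n^{\eta/2}/(2m)$. The probability that $z_0\in B(z_{2t})$ and $\pi_{2t}<\tau$ is at most $\tau\max_x|B(x)|\le\theta/2$. So $\Pr[\pi_{2t}\ge\tau]\ge\theta/2$.

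Given $z_i$ and $z_{2t}$, the row $z_0$ has law $p_i(\cdot\mid z_i)$, and thus $\E[\pi_{2t}/\pi_i]\le1$. By Markov's inequality, the probability that $\pi_{2t}/\pi_i>8t/\theta$ for some $i<2t$ is at most $\theta/4$. Therefore, with probability at least $\theta/4$,
\[
\pi_i\ge\frac{\theta\tau}{8t}\ge\frac{n^{\eta/3}}m\qquad\text{for all }i\le2t.
\]
In that case $\pi_0=1$ and $\pi_{2t}\ge1/n$, so $\pi_{j+1}\ge\beta\pi_j$ for some $j$. Let $\mathcal E_{j,N}$ be the event that
\[
\frac1{2N}<\pi_j\le\frac1N\qquad\text{and}\qquad\pi_{j+1}\ge\frac\beta{2N}.
\]
We have shown that $\sum_{j,N}\Pr[\mathcal E_{j,N}]\ge\theta/4$, where the sum is over the $O(\log n)$ choices of the algorithm.

\emph{Equal labels.} Fix $j$ and $N$, and an edge $zz'$ of $E$ with $z$ on the side of $z_j$. Let $W$ be the set of rows $x$ with $1/(2N)<p_j(x\mid z)\le1/N$ and $p_{j+1}(x\mid z')\ge\beta/(2N)$. Then
\[
\Pr[\mathcal E_{j,N}\mid z_j=z,\ z_{j+1}=z']\le|W|/N.
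\]
A row of $W$ belongs to $S(z)$ with probability at least $1/3$ and, independently, to $S(z')$ with probability at least $\beta/3$. Given these sets, $z$ and $z'$ get the same label with probability $|S(z)\cap S(z')|/|S(z)\cup S(z')|$. So they get the same label with probability at least $\beta|W|/(18N)$.

We average over the edges and over $j$ and $N$, and recall that $E$ contains a fraction $\Omega(1/\log n)$ of the uncovered ones. The expected fraction of uncovered ones whose two ends get the same label is $\Omega(\beta\theta/\log^2n)$, which exceeds $2n^{-\eps/2}$.

It remains to bound the number of rows with a given label $x_0$. The degrees of the rows in $E$ differ by a factor of at most two, so $\sum_xp_i(x_0\mid x)\le2\sum_xp_i(x\mid x_0)=2$ for even $i$. The events $x_0\in S(x)$ are independent, and at most $2N$ of them occur in expectation. As $n^{-\eta/4}m\ge\max(12N,n^{3\eta/4})$, Chernoff's bound shows that a rectangle is discarded with probability only $n^{-\omega(1)}$.
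\end{proof}

Iterating this lemma makes the rectangles dense.

\begin{lemma}\label{lem:dense}
For every $\eps$ there is $\delta>0$ with the following property. Given a $0/1$ matrix $\Gamma$ with $\gamma_2(\Gamma)\le n^\delta$, an $\eps$-fast algorithm finds a cover by rectangles $X_i\times Y_i$, of load at most $n^\eps$, such that every column in $Y_i$ has at least $n^{-\eps}|X_i|$ ones in $X_i$.
\end{lemma}

\begin{proof}
The columns with at least $n^{-\eps}|X|$ ones form, together with $X$, one rectangle of the cover. To the other columns apply Lemma~\ref{lem:shrink}, with $\eps$ in place of $\eta$ and $\eps^2/10$ in place of $\eps$, and recurse in each rectangle obtained. The number of rows shrinks by a factor $n^{\eps/4}$ at each level, so the depth is at most $4/\eps$. Each row or column thus belongs to $O(n^{2\eps/5})$ subproblems. This bounds both the load and the time.
\end{proof}

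\paragraph{Remarks.}
The random walk argument is adapted from Arora, Barak, and Steurer~\cite{ABS15}, who showed that a graph with many large eigenvalues has a small set of poor expansion. The labels are min-hashes in the sense of Broder~\cite{Bro97}. The vectors are used only in the analysis, so the algorithm solves no semidefinite program.

\subsection{From covers to signed sums}

Plain inclusion--exclusion for a cover of load $K$ costs a factor $2^K$. To do better we want to use the VC-dimension, but the rectangles found so far have arbitrary sides. So we first replace them. A set of columns is \defn{determined} by a set of rows if the membership of a column depends only on its entries in those rows.

\begin{lemma}\label{lem:simple}
For every $\eps$ there is $\delta>0$ with the following property. Let $\Gamma$ be a $0/1$ matrix with $\gamma_2(\Gamma)\le n^\delta$ and at most $\Delta$ ones in each column. Then an $\eps$-fast algorithm finds a cover of load at most $n^\eps$ in which each rectangle has at most $n^\eps\Delta$ rows, and a column set determined by at most $n^\eps$ rows of $\Gamma$.
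\end{lemma}

\begin{proof}
Let $K=n^{\eps^2/100}$. Lemma~\ref{lem:dense} gives a cover by rectangles $X_i\times Y_i$, of load at most $K$, in which each column of $Y_i$ has at least $|X_i|/K$ ones in $X_i$. In particular $|X_i|\le K\Delta$.

For each $i$, sample $q=\lceil K\log^2n\rceil$ rows of $X_i$ with repetition. Let $Y_i^*$ be the set of all columns with at least $q/(2K)$ ones in the sample. By Chernoff's bound, $Y_i\subseteq Y_i^*$, and every column in $Y_i^*$ has at least $|X_i|/(4K)$ ones in $X_i$.

Draw an arc $i\to j$ if $|X_i\cap X_j|\ge|X_i|/(4K^2)$, with loops allowed, and put $D=4K^3$. We have the following.
\begin{enumerate}[label=(\alph*),nosep]
\item Every $y\in Y_i^*$ belongs to $Y_j$ for some arc $i\to j$.
\item At most $D$ arcs leave any $i$.
\item For every $j$, $\sum_{i:\,i\to j}|X_i|\le D|X_j|$.
\end{enumerate}
Indeed, (a) holds because the ones of $y$ are covered by at most $K$ rectangles. Both (b) and (c) follow from $\sum_{j}|X_i\cap X_j|\le K|X_i|$.

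Call an arc $i\to j$ \defn{long} if $|X_j|>n^{\eps/2}|X_i|$. A path of long arcs has length at most $2/\eps$. Define
\[
Y_i'=Y_i^*\setminus\bigcup_{i\to j\text{ long}}Y_j^*,
\]
and let $X_j'$ be the union of the sets $X_i$ over all $i$ from which $j$ can be reached by a path of long arcs, including $i=j$. We output the nonempty sets $X_j'\times Y_j'$.

These form a cover. A one at $(x,y)$ lies in some $X_i\times Y_i$, and then $y\in Y_i^*$. If $y\notin Y_i'$, there is a long arc $i\to j$ with $y\in Y_j^*$. Repeating this step, we reach an index $j$ with $y\in Y_j'$, and $x\in X_j'$ by definition.

By (b), a row belongs to at most $KD^{3/\eps}$ sets $X'_j$. By (c), $|X_j'|\le D^{3/\eps}|X_j|\le KD^{3/\eps}\Delta$. Here $KD^{3/\eps}=O(n^{\eps/10})$.

Suppose that $y\in Y_i'$. The arc $i\to j$ given by (a) is not long, since $y\in Y_j\subseteq Y_j^*$. There are at most $K$ indices $j$ with $y\in Y_j$, and by (c) each of them receives at most $Dn^{\eps/2}$ arcs that are not long. So $y$ belongs to at most $KDn^{\eps/2}\le n^\eps$ sets $Y_i'$.

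Finally, $Y_i'$ is determined by at most $D+1$ samples, that is, by at most $(D+1)q\le n^\eps$ rows. There are at most $K|X|$ indices, and each $Y_i'$ is computed in time $O(Dq|Y|)$. The arcs and the sets $X'_j$ are found by scanning the indices of each row. So the algorithm is $\eps$-fast.
\end{proof}

We now compute the union of such a cover exactly. Rectangles that overlap the current one heavily are few, and we handle them with their Venn diagram. All the others are handled by inclusion--exclusion, which then has bounded depth.

\begin{lemma}\label{lem:exact}
For all $d$ and $\eps$ there is $\delta>0$ with the following property. Let $\Gamma$ be a $0/1$ matrix with $\gamma_2(\Gamma)\le n^\delta$ and at most $\Delta$ ones in each column. Suppose that, for every $s$, the columns show at most $(s+1)^{2d}$ patterns on any $s$ rows. Then an $\eps$-fast algorithm finds a signed sum $W$ of rectangles, of load at most $n^\eps$ and with at most $n^\eps\Delta$ rows each, such that $W(x,y)=1$ whenever $\Gamma(x,y)=1$.
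\end{lemma}

\begin{proof}
Let $\eta=\eps/(4d)$, $\ell=\lfloor1/\eta\rfloor+1$ and $K=n^{\eps/(4\ell+16d)}$. Apply Lemma~\ref{lem:simple}, with $K$ in place of $n^\eps$, to get a cover by rectangles $R_i=X_i\times Y_i$. We take $W$ to be the indicator of their union.

For a rectangle $R$ and a set $J$ of indices, write $[R,J]$ for the indicator of $R\setminus\bigcup_{j\in J}R_j$. Then
\[
W=\sum_i\,[R_i,\{j:j<i\}].
\]
We expand these terms recursively. A \defn{node} is a term $\pm[R,H\cup J]$ with $H\cap J=\emptyset$, where $H=\emptyset$ for the initial nodes. Let $A$ be the row set of $R$. First move from $J$ to $H$ every index $j$ with $|X_j\cap A|\ge n^{-\eta}|A|$. At most $Kn^\eta$ indices are moved. Then use the identity
\[
[R,H\cup J]=[R,H]-\sum_{i\in J}\big[R\cap R_i,\ H\cup\{j\in J:j<i\}\big].
\]
The terms of the sum with $R\cap R_i\ne\emptyset$ are the children of the node. They inherit the enlarged set $H$.

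A child has fewer than $n^{-\eta}|A|$ rows, so there are at most $\ell$ levels. It follows that $|H|\le\ell Kn^\eta$ throughout, and that each row or column belongs to at most $\ell K^\ell$ nodes.

We have written $W$ as a signed sum of the terms $[R,H]$, one per node. The sets $Y_j$ with $j\in H$ are together determined by at most $|H|K$ rows. So their Venn diagram splits the columns of $R$ into at most $(|H|K+1)^{2d}$ classes. On each class, $[R,H]$ is zero or a single rectangle. The total load is at most
\[
\ell K^\ell(\ell K^2n^\eta+1)^{2d}=O\big(K^{\ell+4d}n^{\eps/2}\big)=O(n^{3\eps/4}).
\]
Every rectangle lies inside some $R_i$, and so has at most $K\Delta$ rows.

The set $J$ need not be stored, since it consists of the indices outside $H$ that are smaller than the last one chosen. A node is processed by scanning, once per class, the at most $K$ indices of each of its rows and columns. This is well within the time bound.
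\end{proof}

\subsection{The algorithm}\label{sec:alg}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
We may assume that $\eps<1$. Let $\eta=\eps/(2d)$, $\eps'=\eta\eps/10$ and $s=\lceil n^\eta\rceil$. Let $\delta'$ be given by Lemma~\ref{lem:exact} for $d$ and $\eps'$, and set $\delta=\delta'/3$. We describe a recursive procedure for any $0/1$ matrix $M$ on $X\times Y$ with VC-dimension at most $d$ and $\gamma_2(M)\le n^\delta$.

Sample $s$ rows with repetition, and group the columns by their pattern on the sample. By the Sauer--Shelah lemma there are at most $(s+1)^d$ groups. Choose one column in each group, and obtain $M'$ by replacing every column with the one chosen in its group. Then $M'$ is a sum of at most $(s+1)^d$ rectangles. By a union bound over pairs of columns, two columns in the same group differ in at most $\Delta=n^{-\eta}|X|\log^2n$ rows.

Let $\Gamma=(M-M')\circ(M-M')$. This is a $0/1$ matrix with at most $\Delta$ ones per column, and $\gamma_2(\Gamma)\le4n^{2\delta}\le n^{\delta'}$. Each column of $\Gamma$ is a function of two columns of $M$, so the hypothesis of Lemma~\ref{lem:exact} on patterns holds. Let $W=\sum_R\pm R$ be the signed sum given by that lemma. Since $W$ equals one wherever $M\ne M'$,
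\[
M=M'+W\circ(M-M')=M'+\sum_R\pm\big(M|_R-M'|_R\big).
\]
The restrictions $M|_R$ and $M'|_R$ arise from $M$ by deleting rows and by deleting or duplicating columns. So they satisfy the same hypotheses as $M$, and we decompose them recursively.

Each of them has at most $n^{\eps'}\Delta\le n^{-\eta/2}|X|$ rows, so the depth is at most $2/\eta$. A row or column therefore belongs to $O((2n^{\eps'})^{2/\eta})=O(n^{\eps/5})$ subproblems. Each subproblem contributes at most $(s+1)^d=O(n^{\eps/2})$ to the load, for a total of at most $n^\eps$. Each is processed by an $\eps'$-fast algorithm, so the total time is $O(n^{2+\eps'+\eps/5})$.
\end{proof}

\paragraph{Remarks.}
The sampling step is the $\eps$-net argument~\cite{HW87} that also underlies Welzl orders~\cite{Wel88}. The norm is needed only to obtain Lemma~\ref{lem:dense} for the matrices $\Gamma$. So the decomposition also exists if, instead of a bound on $\gamma_2$, both the ones and the zeros of $M$ can be covered by monochromatic rectangles with load $n^\delta$. In that case $\Gamma$ has a cover by all-ones rectangles of load $2n^{2\delta}$.

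We do not know whether the bound on $\lambda$ can be improved to $(\gamma_2\log n)^{O_d(1)}$, or whether the assumption on the VC-dimension can be dropped.

\subsection{Signs are necessary}

Theorem~\ref{thm:main} fails for ordinary biclique decompositions, and even for covers of the edges by bicliques, where the size is again the total number of vertices in the bicliques.

\begin{proposition}\label{prop:signs}
There is a hereditary class whose $n$-vertex graphs have signed decompositions of size $O(n\log n)$, but which contains arbitrarily large graphs whose biclique covers all have size $\Omega(n^{5/4})$.
\end{proposition}

\begin{proof}
Let $u=\lceil n^{3/4}\rceil$ and $k=\lceil4\log n\rceil$. Take $n$ independent uniform vectors in $[u]^k$, and join two of them if they differ in every coordinate. With high probability the graph has $(\frac12-o(1))n^2$ edges, and only $o(n)$ pairs agree in two or more coordinates. Delete one vector from each such pair to obtain $G_n$. The class consists of the induced subgraphs of the graphs $G_n$ for large $n$.

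Consider a set of $a$ vertices of $G_n$. For each coordinate and each value shared there by at least two of them, let $V$ be the set of those that share it. The adjacency matrix is the all-ones matrix minus the rectangles $V\times V$, up to a correction on the diagonal. This gives a signed decomposition of size $O(a+\sum|V|)$, which is $O(a\log a)$ if $a>n^{1/10}$.

For $a\le n^{1/10}$, reveal the entries of $a$ fixed vectors one by one. Each entry repeats an earlier value in its coordinate with probability at most $a/u$. The probability that some set of at most $n^{1/10}$ vectors has at least twice as many repeats as vectors is at most $\sum_{a\le n^{1/10}}n^a(a^2k/u)^{2a}=o(1)$. So we may assume that $\sum|V|<4a$ for all such sets.

In a biclique, the two sides take disjoint sets of values in each coordinate. So one side takes at most $u/2$ values in each of at least $k/2$ coordinates. The probability that some $5u$ vectors have this property is at most $2^{k(u+1)}n^{5u}2^{-5uk/2}=o(1)$. Hence every biclique has a side with fewer than $5u$ vertices, and a cover of size $s$ covers at most $5us$ edges. This gives $s=\Omega(n^{5/4})$.
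\end{proof}

\section{Compact representations from Zarankiewicz bounds}

In this section we prove Theorem~\ref{thm:linear}. We know that (i) implies (iii). A Boolean function is a multilinear polynomial, so the $k$-combinations of $M$ have $\gamma_2$ bounded in terms of $k$ and $\gamma_2(M)$. Tomon~\cite{Tom25} proved that a $K_{t,t}$-free bipartite graph with $N$ vertices and $\gamma_2\le\gamma$ has $O_{\gamma,t}(N)$ edges. Thus (iii) implies (ii), and it remains to show that (ii) implies (i).

Duplicate rows do not affect $\lambda$, so we regard a matrix as a set $X\subseteq\{0,1\}^Y$. Its \defn{Littlestone dimension} is the largest depth of a complete binary decision tree that queries coordinates and in which every leaf is reached by a member of $X$. A \defn{$k$-junta} is a subset of $\{0,1\}^Y$ whose membership depends on at most $k$ coordinates.

\begin{lemma}\label{lem:junta}
For every $r$ and every function $c$ there is $K$ with the following property. Let $X\subseteq\{0,1\}^Y$ have Littlestone dimension at most $r$ and satisfy linear Zarankiewicz bounds with function $c$. Then there is a family $\U$ of $K$-juntas such that
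\begin{enumerate}[label=(\alph*),nosep]
\item each $x\in X$ belongs to at most $K$ members of $\U$, and
\item for each $y\in Y$, the function $x\mapsto x_y$ agrees on $X$ with a signed sum of at most $K$ indicators of members of $\U$, repetitions being allowed.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $r$. If $|X|\le1$, which includes the case $r=0$, take $\U=\{\{0,1\}^Y\}$. Let $r\ge1$ and $s=3(3r)^r$.

\emph{Centers.} Call $S\subseteq X$ \defn{concentrated} if $3\le|S|\le s$ and, in each coordinate, all but at most $|S|/(3r)$ members of $S$ agree. The \defn{center} of $S$ is its coordinatewise majority. Let $X'$ be the set of all centers.

Any $s$ members of $X$ contain a concentrated set. Indeed, a set $S$ with $3\le|S|\le s$ that is not concentrated is split by some coordinate into two parts larger than $|S|/(3r)$. One of them has smaller Littlestone dimension than $S$, and we pass to that part. After $r$ such steps we would have a set of dimension zero with at least three members, which is impossible. Consequently, a subcube that contains $s$ members of $X$ contains a member of $X'$.

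The set $X'$ has Littlestone dimension at most $r-1$. Otherwise, take a tree of depth $r$ for $X'$. If the center of $S$ reaches a leaf, then so do at least $2|S|/3\ge2$ members of $S$. One more query separates two of them, and we get a tree of depth $r+1$ for $X$.

Every center is the majority of $s!$ members of $X$, listed with repetitions. So $k$-combinations of $X'$ are $(k\cdot s!)$-combinations of $X$. By induction there is a family $\U'$ for $X'$, with a constant $K'$.

\emph{Isolated points.} Put $q=K'(K'+1)+1$ and $t=2^qs$. Call $x\in X$ \defn{isolated} if it is the only member of $X$ in some $(q+s)$-junta, and fix such a junta $Q_x$. We claim that
\begin{equation}\label{eq:isolated}
\text{a $q$-junta disjoint from $X'$ contains fewer than $t$ members of $X$, all isolated.}
\end{equation}
Indeed, the junta is a union of at most $2^q$ subcubes, each fixing at most $q$ coordinates. Each subcube contains fewer than $s$ members of $X$. Any one of these is separated from the others by fewer than $s$ further coordinates.

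\emph{The new family.} Consider the incidence graph between $X$ and $\U'$. The intersection of $K'+1$ distinct members of $\U'$ is a $q$-junta disjoint from $X'$. By~\eqref{eq:isolated}, the graph is $K_{t,t}$-free, and each vertex $x\in X$ of degree greater than $K'$ is isolated in the above sense.

If we group the members of $\U'$ by the Boolean function that defines them, the graph splits into at most $2^{2^{K'}}$ graphs, each a $K'$-combination of $X$. The same is true of its induced subgraphs. So the graph has bounded degeneracy, and we can orient it with all out-degrees at most a constant $\kappa$.

For $U\in\U'$, let $P_U$ be the set of isolated points that are out-neighbors of $U$, and define $\tilde U=U\setminus\bigcup_{x\in P_U}Q_x$. This set depends on at most $K'+\kappa(q+s)$ coordinates, and
\begin{equation}\label{eq:replace}
\mathbf 1_U=\mathbf 1_{\tilde U}+\sum_{x\in P_U}\mathbf 1_{Q_x}\qquad\text{on }X.
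\end{equation}
Let $\U$ consist of the sets $\tilde U$ and the sets $Q_x$. An isolated point lies in at most $\kappa+1$ members of $\U$, and any other point of $X$ in at most $K'$. This proves (a).

For (b), fix $y\in Y$. By induction there is a function $f(x)=x_y-\sum_i\pm\mathbf 1_{U_i}(x)$, with at most $K'$ terms $U_i\in\U'$, that vanishes on $X'$. It takes integer values, satisfies $|f|\le K'+1$, and depends on at most $q$ coordinates. We apply~\eqref{eq:isolated} to its support. On $X$, the function $f$ is therefore a signed sum of at most $(K'+1)t$ indicators of sets $Q_x$. Substituting~\eqref{eq:replace} for each $U_i$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Assume (ii). A class of unbounded Littlestone dimension contains, as submatrices, the matrices of the relation $i\le j$ on $[h]$ for all $h$~\cite[Lemma~6.7.9]{Hod97}. Every incidence graph of points and axis-parallel rectangles in the plane is a $4$-combination of such a matrix. There are $K_{2,2}$-free graphs of this kind with $N$ vertices and $\Omega(N\log N/\log\log N)$ edges~\cite{Cha90,BCSTT21}. So the Littlestone dimension is bounded, and Lemma~\ref{lem:junta} applies.

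We obtain integers $a_{U,y}$ with $M(x,y)=\sum_{U}a_{U,y}\mathbf 1_U(x)$ and $\sum_U|a_{U,y}|\le K$. For each $U\in\U$ and $1\le j\le K$, take $(U\cap X)\times\{y:a_{U,y}\ge j\}$ with a plus sign and $(U\cap X)\times\{y:a_{U,y}\le-j\}$ with a minus sign, omitting empty sets. This is a signed decomposition of load at most $2K^2$.
\end{proof}

\paragraph{Remarks.}
Concentrated sets are the good sets of Malliaris and Shelah~\cite{MS14}, and Littlestone dimension is also used in~\cite{GH25}. The set $X'$ is a finite analogue of the Cantor--Bendixson derivative, and $\U$ imitates the point-finite systems of neighborhoods found in scattered Eberlein compacta~\cite{Als79}. We do not know whether, for bounded Littlestone dimension, it suffices to assume linear Zarankiewicz bounds for the submatrices and their complements.

\section{Applications}

Throughout this section, $\C$ is a class satisfying the conditions of Theorem~\ref{thm:main} unless stated otherwise, and $\eps>0$ is fixed. Theorems~\ref{thm:mult} and~\ref{thm:apsp} together prove Corollary~\ref{cor:semilinear}.

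\subsection{Matrix multiplication}\label{sec:mult}

\begin{theorem}\label{thm:mult}
Given the adjacency matrix $M$ of an $n$-vertex graph in $\C$ and any $P\in\mathbb R^{n\times n}$, the product $MP$ can be computed in randomized time $O(n^{2+\eps})$.
\end{theorem}

\begin{proof}
Compute a signed decomposition of load $O(n^\eps)$. To multiply $A\times B$ with a vector, sum the entries indexed by $B$ and write the result in the positions indexed by $A$. Each column of $P$ thus costs $O(n^{1+\eps})$ additions and subtractions.
\end{proof}

This is a circuit of depth two. The next result shows that greater depth does not enlarge the range of hereditary classes that can be handled in almost linear size, as long as the depth stays bounded.

\begin{corollary}\label{cor:depth}
A hereditary class satisfies the conditions of Theorem~\ref{thm:main} if its $n\times n$ adjacency matrices $M$ satisfy either of the following:
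\begin{enumerate}[label=(\alph*),nosep]
\item $M$ is a product of a bounded number of matrices with entries in $\{0,\pm1\}$, which have $n^{1+o(1)}$ nonzero entries in total;
\item the map $v\mapsto Mv$ is computed by a circuit, of any depth, with $o(n\log n)$ additions and subtractions.
\end{enumerate}
\end{corollary}

\begin{proof}
We verify (v). A $k\times k$ submatrix $B$ lies in an adjacency matrix $M$ of the class with $n\le2k$.

In case (a) we argue as Pudl\'ak~\cite{Pud00} does. The product of the $k$ largest singular values is submultiplicative, and for $M$ it bounds $|\det B|$. For a factor with $w$ nonzero entries it is at most $(w/k)^{k/2}=k^{o(k)}$.

In case (b) we use Morgenstern's observation~\cite{Mor73} that each operation at most doubles the largest minor of the linear forms computed so far. Hence $|\det B|\le2^{o(k\log k)}$.
\end{proof}

For example, a hereditary class has \defn{bounded symmetric difference} if each of its graphs with at least two vertices has two vertices $u,v$ whose neighborhoods differ in $O(1)$ vertices; see~\cite{BDSZ24}. Subtracting the row and column of $v$ from those of $u$ leaves the matrix of $G-u$, bordered by $O(1)$ bounded nonzero entries. By induction, $O(n)$ operations suffice in (b). So these classes have signed decompositions of size $n^{1+o(1)}$.

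\subsection{Shortest paths}\label{sec:apsp}

The usual breadth-first search on biclique covers~\cite{FM95} cannot cope with negative rectangles. We replace it by counting.

\begin{lemma}\label{lem:bfs}
Given a signed decomposition of load $K\ge1$ of an $n$-vertex graph, a breadth-first search tree from any vertex can be computed in time $O(Kn\log^2n)$.
\end{lemma}

\begin{proof}
Number the vertices from $1$ to $n$. For each rectangle, keep its undiscovered columns in a balanced search tree with subtree sizes. Marking a vertex as discovered takes time $O(K\log n)$. For a vertex $v$ and a number $i$, the number of undiscovered neighbors of $v$ among $1,\dots,i$ is a signed sum of at most $K$ counts, one for each rectangle that has $v$ as a row. A binary search on $i$ thus finds an undiscovered neighbor of $v$, or reports that there is none, in time $O(K\log^2n)$. Breadth-first search makes at most $2n$ such queries.
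\end{proof}

We compute one decomposition of load $O(n^{\eps/2})$ and apply the lemma from every vertex.

\begin{theorem}\label{thm:apsp}
All-pairs shortest paths in unweighted $n$-vertex graphs of $\C$ can be computed in randomized time $O(n^{2+\eps})$.
\end{theorem}

Storing one sum per rectangle also lets us update the weight of a vertex, or report the total weight of a neighborhood, with $n^{o(1)}$ group operations. This is a qualitative converse to the discrepancy lower bound of Larsen~\cite{Lar14} for dynamic range counting.

\subsection{Quantum circuit complexity}\label{sec:quantum}

The \defn{graph state} of a graph $G$ on $[n]$ is $2^{-n/2}\sum_{s\in\{0,1\}^n}(-1)^{q(s)}|s\rangle$, where $q(s)=\sum_{uv\in E(G)}s_us_v$. A \defn{stabilizer circuit} is built from Hadamard, phase, $CNOT$ and $CZ$ gates. Small biclique decompositions yield small stabilizer circuits~\cite{CMY26}, and signs do no harm because only the parity of $q$ matters.

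\begin{theorem}
The graph state of every $n$-vertex graph in $\C$ can be prepared from $|0\rangle^{\otimes n}$ by a stabilizer circuit with $n^{1+o(1)}$ gates.
\end{theorem}

\begin{proof}
Repeated halving partitions $\{(u,v):u<v\}$ into rectangles with disjoint sides and load $O(\log n)$. Intersect them with the rectangles of a signed decomposition of load $n^{o(1)}$. This gives pairs of disjoint sets $A_i,B_i$ of total size $n^{1+o(1)}$ with
\[
q(s)\equiv\sum_i\Big(\sum_{u\in A_i}s_u\Big)\Big(\sum_{v\in B_i}s_v\Big)\pmod 2 .
\]
Apply a Hadamard gate to every qubit. For each $i$, use $CNOT$ gates to collect the parity of $A_i$ in one qubit of $A_i$, and the parity of $B_i$ in one qubit of $B_i$. Apply $CZ$ to these two qubits, and undo the $CNOT$ gates. This multiplies $|s\rangle$ by the sign of the $i$th term, using $O(|A_i|+|B_i|)$ gates.
\end{proof}

\end{document}
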